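\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}

\title{Coupling random walks on nilpotent Lie groups:\\ the Choquet--Deny theorem fails from step three onwards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can a random walk on a connected nilpotent Lie group have a non-constant bounded continuous harmonic function? This is known to be impossible in step at most two and, by a 1973 theorem of Guivarc'h, whenever the increments have a finite moment of some positive order. We show that it is possible in general. Every simply connected nilpotent Lie group of step at least three carries a symmetric random walk, generating a dense subgroup, which has such a function. Consequently a connected nilpotent Lie group $G$ has the Choquet--Deny property if and only if $[G,[G,G]]$ is relatively compact. In our examples $(\log(1+|x|))^\alpha$ is integrable for every $\alpha<1$, while integrability for $\alpha=1$ forces all bounded continuous harmonic functions to be constant. The construction involves a shear like that in the analysis of look-ahead couplings of the Kolmogorov diffusion due to Banerjee and Kendall.
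\end{abstract}

\noindent\emph{Keywords:} Choquet--Deny theorem; coupling; Engel group; finite-look-ahead coupling; harmonic function; Kolmogorov diffusion; Liouville property; nilpotent Lie group; Poisson boundary.

\section{Introduction}\label{sec:intro}

This paper concerns the most basic question about coupling on a nilpotent group: whether two copies of a random walk, begun at different points, can be brought together at all. No restriction is placed on how far the coupling may look into the future. The obstructions are then bounded harmonic functions, so the question belongs to the long effort to extend the Choquet--Deny theorem beyond abelian groups. We first fix the terminology and review what is known, and then describe the construction and an analogy from coupling theory.

\subsection{The Choquet--Deny property}

Let $\mu$ be a Borel probability measure on a second countable locally compact group $G$. The associated random walk is $X_n=h_1\cdots h_n$, where the $h_i$ are independent with law $\mu$ and $X_0=\id$. We call $\mu$ \emph{adapted} if its support generates a dense subgroup, and \emph{symmetric} if $h_1^{-1}$ also has law $\mu$. A bounded function $f$ is \emph{harmonic} if
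\[
 f(x)=\int_G f(xh)\,\mu(dh)\qquad\text{for all }x\in G.
\]

\begin{definition}
The measure $\mu$ is \emph{Liouville} if all its bounded continuous harmonic functions are constant. The group $G$ has the \emph{Choquet--Deny property} if every adapted $\mu$ is Liouville.
\end{definition}

We write $G_1=G$ and $G_{j+1}=[G,G_j]$. The \emph{step} of a nilpotent group is the last $r$ for which $G_r$ is non-trivial. A simply connected nilpotent Lie group is always assumed connected. For such a group $\log:G\to\g$ is a diffeomorphism onto the Lie algebra, and it carries Haar measure to Lebesgue measure. We fix a Euclidean norm on $\g$ and put $|x|=|\log x|$.

\subsection{Liouville theorems on nilpotent groups}\label{sec:known}

Choquet and Deny \cite{CD} proved that abelian groups have the property. Dynkin and Maljutov \cite{DM} treated discrete nilpotent groups, and the countable groups with the property have been classified by Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}.

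On a connected nilpotent Lie group, an adapted measure is known to be Liouville in each of the following cases.
\begin{itemize}
\item Some convolution power of $\mu$ is non-singular with respect to Haar measure \cite{Azencott,Guivarch}.
\item The measure $\mu$ has a finite moment of some positive order (Guivarc'h \cite{Guivarch}).
\item The step is at most two \cite{Guivarch,Johnson}.
\end{itemize}
Johnson \cite{Johnson} records the general case as an open question. Raugi \cite{Raugi} subsequently published a proof that all nilpotent groups have the property. To our knowledge that argument is complete only in step two, and later treatments \cite{JR,BB,KL} continue to impose hypotheses on the group or on the measure. Theorem~\ref{thm:main} below shows that the general statement is false.

\subsection{Look-ahead and shear}\label{sec:shear}

Banerjee and Kendall \cite{BK} studied couplings of the Kolmogorov diffusion, which consists of Brownian motion and its iterated time integrals. Between noise increments its state is moved by a unipotent matrix $H(t)$, which we call the \emph{shear}. To remove a discrepancy in a high coordinate, a coupling must first create one in a lower coordinate, and the shear then amplifies it. A coupling which looks ahead over a block of time can plan for this. Its success depends on a contest between the length of the blocks and the growth of the shear. Their coupling is efficient with geometrically growing blocks, but can fail altogether with blocks of unit length \cite[Section~4]{BK}.

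In our walks a similar shear defeats \emph{every} coupling. The model case is the Engel group $\R\ltimes\R^3$, in which $\R$ acts by the shear of the Kolmogorov diffusion with two time integrals. Suppose a walk receives kicks $a_i$ at integer clock readings $t_i$. It then records
\[
 \sum_i a_i,\qquad \sum_i a_it_i,\qquad \tfrac12\sum_i a_it_i^2 .
\]
Moving one kick from $t$ to $t+1$ changes the last sum by about $a_it$. We use a heavy-tailed clock, which during the $k$th block reads at least of order $R_k$. The block can be altered visibly in only $R_k^{o(1)}$ ways. For generic kicks no such alteration leaves a discrepancy of moderate size. Two paths which end close together must therefore agree in their last block, then in the one before, and so on. In step two the sum involving $t_i^2$ is absent, and the argument has no purchase.

Two ingredients have precedents. Reading off a trajectory from the records of a heavy-tailed variable is the method of \cite{FHTV} and of Erschler and Kaimanovich \cite{EK} for countable groups. It cannot work for countable nilpotent groups, which have the Choquet--Deny property. What makes it work here is that the kicks come from a Cantor set, each new record making one more level of that set visible. Genericity of the kicks is obtained from the Remez-type inequality of Brudnyi and Ganzburg \cite{BG}.

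\subsection{Questions}

We address three questions.
\begin{itemize}
\item[Q1:] Does every nilpotent Lie group have the Choquet--Deny property?
\item[Q2:] If not, how far can Guivarc'h's moment hypothesis be weakened?
\item[Q3:] Exactly which connected nilpotent Lie groups have the property?
\end{itemize}

Section~\ref{sec:calc} contains the calculations for sheared products. Section~\ref{sec:negative} answers Q1 in the negative, on every simply connected group of step at least three (Theorem~\ref{thm:main}). Section~\ref{sec:positive} shows that a finite logarithmic moment suffices for the Liouville property (Theorem~\ref{thm:log}). Since our counterexamples have all lower powers of the logarithm integrable, this answers Q2 on the scale of powers of the logarithm. The same section answers Q3 (Theorem~\ref{thm:class}). Section~\ref{sec:conc} describes what remains open.

\section{Explicit calculations for sheared products}\label{sec:calc}

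Let $G$ be a simply connected nilpotent Lie group of step $r$ and dimension $d$. The letter $C$ denotes constants depending only on $G$ and on the choices of basis, norm and linear functionals below. We begin with two standard facts.

\begin{lemma}\label{lem:bch}
The map $\Phi(z_1,\dots,z_n)=\log(\exp z_1\cdots\exp z_n)$ is polynomial of degree at most $r$. If all the $z_i,z_i'\in\g$ have norm at most $M$, where $M\ge1$, then
\[
 |\Phi(z)|\le C(nM)^r,\qquad |\Phi(z)-\Phi(z')|\le C(nM)^r\max_i|z_i-z_i'| .
\]
\end{lemma}

\begin{proof}
By the Baker--Campbell--Hausdorff--Dynkin formula, $\Phi$ is a linear combination of the iterated brackets of $z_{i_1},\dots,z_{i_j}$, for $j\le r$. The coefficients are bounded in terms of $r$ alone, and there are at most $rn^r$ such brackets.
\end{proof}

\begin{lemma}\label{lem:dense}
If a subgroup $\Gamma\le G$ has dense image in $G/G_2$, then $\Gamma\cap G_r$ is dense in $G_r$ and $\Gamma$ is dense in $G$.
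\end{lemma}

\begin{proof}
The $r$-fold commutator induces a multilinear map $(G/G_2)^r\to G_r$ whose values generate $G_r$. By continuity, the $r$-fold commutators of elements of $\Gamma$ generate a dense subgroup of $G_r$. The second assertion follows by induction on $r$, applied to $G/G_r$.
\end{proof}

For the rest of this section and throughout Section~\ref{sec:negative}, assume $r\ge3$. Then $(\ad x)^2\ne0$ for some $x\in\g$. Indeed, otherwise polarization would make $[x,[y,z]]$ alternating, and the Jacobi identity would give $3[x,[y,z]]=0$. The condition $(\ad x)^2\ne0$ is open, so there is a basis $e_1,\dots,e_d$ of $\g$ with
\[
 e_1\notin[\g,\g],\qquad [e_1,[e_1,e_2]]\ne0 .
\]
We use it to identify $\g$ with $\R^d$. Define the shear by $H(t)=e^{t\ad e_1}$. It is a polynomial in $t$ of degree at most $r-1$, and
\begin{equation}\label{eq:conj}
 \exp(te_1)\exp(z)=\exp(H(t)z)\exp(te_1),\qquad H(s)H(t)=H(s+t),\qquad H(t)e_1=e_1 .
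\end{equation}
Since $\ad e_1$ is nilpotent, the non-zero vectors among $(\ad e_1)^je_2$, $j\ge0$, are linearly independent. So there are linear functionals $\lambda_1,\lambda_2$ with $\lambda_i((\ad e_1)^je_2)=\delta_{ij}$. They satisfy
\begin{equation}\label{eq:lambda}
 \lambda_1(H(t)e_2)=t,\qquad \lambda_2(H(t)e_2)=t^2/2,\qquad \lambda_2([e_1,H(t)e_2])=t .
\end{equation}
Fix also a functional $\lambda_0$ which vanishes on $[\g,\g]$ and has $\lambda_0(e_1)=1$. Then $\lambda_0\circ\log$ is a homomorphism $G\to\R$, and $\lambda_0\circ H(t)=\lambda_0$.

Our scales, for $k\ge1$, are
\begin{equation}\label{eq:scales}
 b=16r^2,\qquad Q=b^3+d,\qquad R_k=2^{b^k},\qquad \eps_k=R_k^{-1/4},\qquad N_k=\lfloor b^k/k^2\rfloor .
\end{equation}
Thus $R_{k+1}=R_k^{\,b}$ and $\eps_{k+1}=R_k^{-4r^2}$. Any quantity of size $\exp(O(kN_k))$ is $R_k^{o(1)}$ as $k\to\infty$.

Let $\theta=(\theta_w)$ be a family of points of $[-1,1]^d$, indexed by the non-empty finite strings $w$ over $\{1,\dots,Q\}$. Write $\xi|j$ for the first $j$ symbols of a string $\xi$. For an infinite string $\xi$, and a string $w$ of length $k$, put
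\[
 a(\xi)=\sum_{j\ge1}\eps_j\theta_{\xi|j},\qquad a_k(w)=\sum_{j=1}^k\eps_j\theta_{w|j}.
\]
Then
\begin{equation}\label{eq:trunc}
 |a(\xi)|\le C,\qquad |a_k(w)|\le C,\qquad |a(\xi)-a_k(\xi|k)|\le C\eps_{k+1}.
\end{equation}

The next definition describes a piece of path as seen at the $k$th scale.

\begin{definition}\label{def:word}
A \emph{$k$-word} is a sequence $\bw=(t_i,\eta_i,w_i)_{i=1}^n$ of \emph{letters}, with $0\le n\le N_k$, of the following form.
\begin{itemize}
\item The \emph{labels} $w_i$ are distinct strings of length $k$, and $\eta_i\in\{-1,1\}$.
\item We have $t_i=s+2\sum_{l<i}\tau_l+\tau_i$. Here $s$ is an integer with $|s|\le b^k$, and $\tau_l=u_lR_{L_l}$ for integers $1\le L_l\le k$ and $1\le|u_l|\le Q^{L_l}$.
\end{itemize}
A letter is \emph{remote} if $|t_i|\ge R_k/3$. The \emph{remote part} of $\bw$ is the ordered subsequence of its remote letters. The \emph{product} of $\bw$ is
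\[
 \Pi(\bw)=\exp\big(\eta_1H(t_1)a_k(w_1)\big)\cdots\exp\big(\eta_nH(t_n)a_k(w_n)\big).
\]
\end{definition}

The $t_i$ are integers, and $|t_i|\le R_k^2$ once $k$ is large. The number of $k$-words is at most
\begin{equation}\label{eq:count}
 (2b^k+1)(N_k+1)(4kQ^{2k})^{N_k}=R_k^{o(1)} .
\end{equation}

Here is the place where the shear, and the assumption $r\ge3$, do their work.

\begin{lemma}\label{lem:shear}
Let $\bw,\bw'$ be $k$-words with different remote parts, and regard $\Delta=\log(\Pi(\bw')\Pi(\bw)^{-1})$ as a function of $\theta$. Then for $i=1$ or $i=2$,
\[
 \sup_\theta|\lambda_i(\Delta)|\ge C^{-1}R_k^{1/2}.
\]
\end{lemma}

\begin{proof}
The coefficients of a polynomial of degree at most $r$ in two variables are bounded by a constant times its supremum on $[-1,1]^2$. So it is enough to set all but one or two coordinates of $\theta$ to zero and to find a large coefficient. Recall that a label occurs at most once in each word.

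Suppose first that some remote letter $(t,\eta,w)$ of one word is not a letter of the other. Exchanging the words changes only the sign of $\Delta$, so we may assume that the letter belongs to $\bw$. Take $\theta_w=xe_2$, and set all other entries of $\theta$ to zero. Let $v$ be the coefficient of $x$ in $\Delta$.

If $w$ is not a label of $\bw'$, then $v=-\eps_k\eta H(t)e_2$, and \eqref{eq:lambda} gives $|\lambda_2(v)|=\eps_kt^2/2$. Otherwise $\bw'$ has a letter $(t',\eta',w)$ with $(t',\eta')\ne(t,\eta)$, and
\[
 v=\eps_k\big(\eta'H(t')-\eta H(t)\big)e_2 .
\]
If $\eta'=-\eta$, then $|\lambda_2(v)|\ge\eps_kt^2/2$. If $\eta'=\eta$, then $|t'-t|\ge1$ and
\[
 |\lambda_1(v)|=\eps_k|t'-t|,\qquad |\lambda_2(v)|=\tfrac12\eps_k|t'-t|\,|t'+t| .
\]
One of $|t'-t|$ and $|t'+t|$ is at least $|t|$. In every case, then, $|\lambda_1(v)|$ or $|\lambda_2(v)|$ is at least $\eps_k|t|/2\ge R_k^{3/4}/6$.

It remains to consider words with the same set of remote letters. Then there are two such letters, $(t,\eta,w)$ and $(\tilde t,\tilde\eta,\tilde w)$, which occur in this order in $\bw$ and in the opposite order in $\bw'$. Take $\theta_w=xe_1$ and $\theta_{\tilde w}=ye_2$, and set all other entries to zero. With $U=x\eta\eps_ke_1$ and $V=y\tilde\eta\eps_kH(\tilde t)e_2$ we have
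\[
 \Pi(\bw')\Pi(\bw)^{-1}=\exp(V)\exp(U)\exp(-V)\exp(-U).
\]
The coefficient of $xy$ in $\Delta$ is therefore $\pm\eps_k^2[e_1,H(\tilde t)e_2]$. By \eqref{eq:lambda}, its image under $\lambda_2$ has modulus $\eps_k^2|\tilde t|\ge R_k^{1/2}/3$.
\end{proof}

We now use the inequality of Brudnyi and Ganzburg \cite{BG}. If $V\subset\R^p$ is a convex body, $E\subset V$ is measurable with positive volume, and $P$ is a real polynomial of degree at most $r$, then
\begin{equation}\label{eq:remez}
 \sup_V|P|\le\Big(\frac{4p\operatorname{vol}V}{\operatorname{vol}E}\Big)^r\sup_E|P| .
\end{equation}

\begin{proposition}\label{prop:generic}
There is a choice of $\theta$ with the following properties.
\begin{enumerate}
\item[(i)] For all large $k$, any two $k$-words with different remote parts satisfy $|\Pi(\bw')\Pi(\bw)^{-1}|>R_k^{1/4}$.
\item[(ii)] The differences $a(\xi)-a(\xi')$ generate a dense additive subgroup of $\g$.
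\end{enumerate}
\end{proposition}

\begin{proof}
Choose the $\theta_w$ independently and uniformly in $[-1,1]^d$. We show that both properties hold almost surely.

Fix a pair of $k$-words with different remote parts, and let $P=\lambda_i(\Delta)$ be supplied by Lemma~\ref{lem:shear}. This is a polynomial of degree at most $r$ in $p\le2dkN_k$ coordinates of $\theta$. If $|\Delta|\le R_k^{1/4}$, then $|P|\le CR_k^{1/4}$. By \eqref{eq:remez}, this event has probability at most
\[
 4p\,(CR_k^{-1/4})^{1/r}=R_k^{-1/(4r)+o(1)} .
\]
By \eqref{eq:count} there are only $R_k^{o(1)}$ pairs. The Borel--Cantelli lemma gives (i).

For each $j$, fix infinite strings $\xi^0,\dots,\xi^d$ which share their first $j-1$ symbols and have distinct $j$th symbols. This is possible because $Q>d$. The $d$ vectors $a(\xi^l)-a(\xi^0)$ have norm at most $C\eps_j$. They have a joint density, so almost surely they form a basis. The lattice they generate comes within $C\eps_j$ of every point of $\g$. Letting $j\to\infty$ gives (ii).
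\end{proof}

From now on $\theta$ is fixed, with these two properties.

\section{Walks which no look-ahead can couple}\label{sec:negative}

We define the walk, identify a likely set of paths, and show that two such paths can come close only if they agree block by block.

\subsection{The walk is symmetric and adapted}

Choose a \emph{level} $L\ge1$ with
\[
 \P[L=k]=p_k=\kappa k^3b^{-k},
\]
where $\kappa$ is the normalizing constant. Given $L$, choose $u$ uniformly from $\{\pm1,\dots,\pm Q^L\}$, and put $\tau=uR_L$. Independently choose a uniform sign $\eta$, and an infinite string $\xi$ with independent uniform symbols. Let $\mu$ be the law of
\begin{equation}\label{eq:step}
 h=\exp(\tau e_1)\exp(\eta\,a(\xi))\exp(\tau e_1).
\end{equation}

\begin{lemma}\label{lem:mu}
The measure $\mu$ is symmetric and adapted, and
\begin{equation}\label{eq:tail}
 \mu\{x:\log(1+|x|)>y\}\le C\,\frac{(\log y)^3}{y}\qquad\text{for }y\ge2 .
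\end{equation}
\end{lemma}

\begin{proof}
Replacing $(\tau,\eta)$ by $(-\tau,-\eta)$ inverts $h$ and preserves its law.

The map $\xi\mapsto a(\xi)$ is continuous, so every element of the form \eqref{eq:step} lies in the support of $\mu$. Hence the image in $G/G_2\cong\g/[\g,\g]$ of the group generated by the support contains the images of all the differences $a(\xi)-a(\xi')$. Proposition~\ref{prop:generic}(ii) and Lemma~\ref{lem:dense} show that $\mu$ is adapted.

Finally, Lemma~\ref{lem:bch} gives $\log(1+|h|)\le Cb^L$, and $\P[L\ge k]\le Ck^3b^{-k}$. This proves \eqref{eq:tail}.
\end{proof}

Let $\omega=(L_i,u_i,\eta_i,\xi_i)_{i\ge1}$ be an independent sequence of such data, defining the increments $h_i$. Put $T_n=2\sum_{i\le n}\tau_i$ and $t_i=T_{i-1}+\tau_i$. By \eqref{eq:conj},
\begin{equation}\label{eq:walk}
 X_n=\Big(\prod_{i=1}^n\exp\big(\eta_iH(t_i)a(\xi_i)\big)\Big)\exp(T_ne_1).
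\end{equation}
All products are ordered by increasing index.

\subsection{Blocks are short and clocks are large}

Let $L_i^*=\max_{l\le i}L_l$. The \emph{$k$th block} is the possibly empty interval $\{i:L_i^*=k\}$. Let $\Omega_m$ be the set of $\omega$ such that the following hold for every $k\ge m$:
\begin{enumerate}
\item[(a)] $L^*_{N_k}>k$, so that the first $k$ blocks together contain fewer than $N_k$ steps;
\item[(b)] the strings $\xi_1|k,\dots,\xi_{N_k}|k$ are distinct;
\item[(c)] $|t_i|\ge R_k/2$ whenever $i\le N_k$ and $L_i^*=k$.
\end{enumerate}
For large $k$, the steps of level less than $k$ among the first $N_k$ contribute at most
\begin{equation}\label{eq:low}
 2N_kQ^kR_{k-1}\le R_k/8
\end{equation}
in absolute value to any $t_i$ with $i\le N_k$.

\begin{lemma}\label{lem:good}
We have $\P[\Omega_m]\to1$ as $m\to\infty$.
\end{lemma}

\begin{proof}
For a given $k$, condition (a) fails with probability at most $\exp(-N_kp_{k+1})\le e^{-k/C}$. Condition (b) fails with probability at most $N_k^2Q^{-k}\le b^{-k}$.

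For (c), condition on all the levels, and take $i\le N_k$ with $L_i^*=k$. The steps of level $k$ contribute $J_iR_k$ to $t_i$. Here $J_i$ is a non-empty sum, with coefficients $1$ or $2$, of independent variables uniform on $\{\pm1,\dots,\pm Q^k\}$. So $J_i=0$ with probability at most $Q^{-k}$. If $J_i\neq0$, then $|t_i|\ge R_k/2$ by \eqref{eq:low}. Thus for large $k$ condition (c) fails with probability at most $N_kQ^{-k}\le b^{-2k}$.

All three bounds are summable in $k$.
\end{proof}

\subsection{Nearby paths agree block by block}

Define the finite set
\[
 \mathcal D_m=\Big\{\log\big(\Pi(\bw')\Pi(\bw)^{-1}\exp(se_1)\big):\ \bw,\bw'\text{ are $m$-words},\ s\in\mathbb Z,\ |s|\le b^m\Big\}\subset\g .
\]
By \eqref{eq:count} it has $R_m^{o(1)}$ elements.

\begin{proposition}\label{prop:rigid}
The following holds for all large $m$. Let $\omega,\omega'\in\Omega_m$ and $n,n'\ge0$, and put $D=X_{n'}(\omega')X_n(\omega)^{-1}$. If $|D|\le1$, then $\log D$ lies within distance $R_m^{-1}$ of $\mathcal D_m$.
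\end{proposition}

\begin{proof}
Primes denote quantities belonging to $\omega'$. Put $s=T'_{n'}-T_n$, which is an integer. For $k\ge m$ define
\[
 Y_k=\prod_{i\le n,\ L_i^*\le k}\exp\big(\eta_iH(t_i+s)a(\xi_i)\big),\qquad
 Y'_k=\prod_{i\le n',\ L_i'^*\le k}\exp\big(\eta'_iH(t'_i)a(\xi'_i)\big),
\]
and $D_k=Y_k'Y_k^{-1}\exp(se_1)$. By \eqref{eq:conj} and \eqref{eq:walk}, $D_k=D$ for all sufficiently large $k$. We shall descend from such a $k$ to $k=m$. Every requirement below that $k$ be large depends only on $G$ and $\theta$, and is met by taking $m$ large.

\emph{Truncation.} Suppose $k\ge m$ and $|D_k|\le2$. By (a), each of $Y_k$ and $Y_k'$ has fewer than $N_k$ factors. Applying $\lambda_0\circ\log$ to $D_k$ and using \eqref{eq:trunc}, we obtain
\[
 |s|\le CN_k\le b^k .
\]
In view of (b), the letters $(t_i+s,\eta_i,\xi_i|k)$ corresponding to the factors of $Y_k$ form a $k$-word $\bw$. Likewise the letters $(t_i',\eta_i',\xi_i'|k)$ corresponding to the factors of $Y_k'$ form a $k$-word $\bw'$. Put
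\[
 \widehat D_k=\Pi(\bw')\Pi(\bw)^{-1}\exp(se_1).
\]
Both $D_k$ and $\widehat D_k$ are products of at most $2N_k+1$ exponentials. All clock readings involved are at most $R_k^2$ in modulus, so the exponents have norm at most $CR_k^{2r-2}$. By \eqref{eq:trunc}, corresponding exponents differ by at most $CR_k^{2r-2}\eps_{k+1}$. Lemma~\ref{lem:bch} gives
\begin{equation}\label{eq:error}
 |\log D_k-\log\widehat D_k|\le C\big(N_kR_k^{2r-2}\big)^rR_k^{2r-2}R_k^{-4r^2}\le R_k^{-2}.
\end{equation}

\emph{Cancellation of the $k$th block.} Suppose in addition that $k>m$. We have $|\widehat D_k|\le3$ and $|s|\le b^k$, so Lemma~\ref{lem:bch} gives
\[
 |\Pi(\bw')\Pi(\bw)^{-1}|=|\widehat D_k\exp(-se_1)|\le Cb^{kr}\le R_k^{1/4}.
\]
By Proposition~\ref{prop:generic}(i), the words $\bw$ and $\bw'$ have the same remote part.

Now $|s|\le R_k/8$. By (c), a letter of either word which comes from the $k$th block has clock reading at least $3R_k/8$ in modulus. By \eqref{eq:low}, a letter from an earlier block has clock reading at most $R_k/4$ in modulus. So the remote letters are exactly those from the $k$th block, and they form a final segment of each word. These identical final segments cancel in $\Pi(\bw')\Pi(\bw)^{-1}$.

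Thus $\widehat D_k$ equals the expression defining $D_{k-1}$, with each $a(\xi)$ replaced by $a_k(\xi|k)$. The estimate in \eqref{eq:error} applies again and gives $|\log\widehat D_k-\log D_{k-1}|\le R_k^{-2}$. Hence
\begin{equation}\label{eq:descend}
 |\log D_k-\log D_{k-1}|\le2R_k^{-2}.
\end{equation}

\emph{Descent.} For large $m$ we have $R_m^{-2}+2\sum_{k>m}R_k^{-2}\le R_m^{-1}\le1$. Starting from $|D|\le1$, downward induction using \eqref{eq:descend} shows that $|D_k|\le2$ for every $k\ge m$. Summing \eqref{eq:descend}, and then using \eqref{eq:error} at $k=m$, we find that $|\log D-\log\widehat D_m|\le R_m^{-1}$. Since $\log\widehat D_m\in\mathcal D_m$, the proof is complete.
\end{proof}

\subsection{The Choquet--Deny theorem fails from step three onwards}

Let $\rho$ be a right-invariant Riemannian distance on $G$.

\begin{theorem}\label{thm:main}
Let $G$ be a simply connected nilpotent Lie group of step at least three. There is a symmetric adapted probability measure $\mu$ on $G$, with
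\[
 \int_G\big(\log(1+|x|)\big)^\alpha\,\mu(dx)<\infty\qquad\text{for every }0<\alpha<1,
\]
which has the following properties.
\begin{enumerate}
\item[(i)] For every $\beta>0$ there are a closed set $A\subset G$, an element $g\in G$ and a number $\delta>0$ such that
\[
 \P[X_n\in A\text{ for all }n\ge0]\ge1-\beta,\qquad \rho(gA,A)\ge\delta .
\]
\item[(ii)] There is a non-constant $\mu$-harmonic function $f:G\to[0,1]$ which is Lipschitz for $\rho$.
\end{enumerate}
\end{theorem}

Part (i) says that under \emph{any} coupling of the walks begun at $g$ and at $\id$, the two trajectories remain at distance at least $\delta$ with probability at least $1-2\beta$.

\begin{proof}
Take the measure $\mu$ of \eqref{eq:step}. Symmetry, adaptedness and the moment bounds follow from Lemma~\ref{lem:mu}.

(i) The $2R_m^{-1}$-neighbourhood of $\mathcal D_m$ has volume at most $R_m^{-d+o(1)}$, which tends to zero. So we may fix $m$ large enough for three things to hold: Proposition~\ref{prop:rigid} applies, $\P[\Omega_m]\ge1-\beta$, and some $v\in\g$ with $|v|\le1/2$ is at distance greater than $2R_m^{-1}$ from $\mathcal D_m$. Put
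\[
 g=\exp v,\qquad A_0=\{X_n(\omega):\omega\in\Omega_m,\ n\ge0\}.
\]
By Proposition~\ref{prop:rigid}, the set $A_0A_0^{-1}$ misses the neighbourhood $\{\exp v':|v'-v|<R_m^{-1}\}$ of $g$. Hence there is $\delta>0$ such that
\[
 \rho(gx,x')=\rho(g,x'x^{-1})\ge\delta\qquad\text{for all }x,x'\in A_0 .
\]
Take $A$ to be the closure of $A_0$.

(ii) Apply (i) with $\beta=1/4$, and define
\[
 F(x)=\max\{0,1-\rho(x,A)/\delta\},\qquad f_N(x)=\frac1N\sum_{n=0}^{N-1}\E F(xX_n).
\]
By right invariance, each $f_N$ is $\delta^{-1}$-Lipschitz for $\rho$, with values in $[0,1]$. By the Arzel\`a--Ascoli theorem, a subsequence converges pointwise to a function $f$ with the same two properties. Moreover
\[
 \Big|\int f_N(xh)\,\mu(dh)-f_N(x)\Big|\le\frac1N ,
\]
so $f$ is harmonic by bounded convergence. When the walk stays in $A$, we have $F(X_n)=1$ and $F(gX_n)=0$ for all $n$. Therefore $f(\id)\ge3/4$ and $f(g)\le1/4$.
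\end{proof}

\section{Sharpness in the moment and in the group}\label{sec:positive}

We now show that the exponent $\alpha$ in Theorem~\ref{thm:main} cannot reach $1$. The proof is the entropy method of Avez \cite{Avez}, Derriennic \cite{Derriennic} and Kaimanovich and Vershik \cite{KV}, applied after smoothing on the left so that $\mu$ may be singular. We claim no novelty for the method, and include the proof to locate the threshold.

\begin{theorem}\label{thm:log}
Let $G$ be a simply connected nilpotent Lie group of any step $r$. Every adapted probability measure $\mu$ on $G$ with $\int\log(1+|x|)\,\mu(dx)<\infty$ is Liouville.
\end{theorem}

\begin{proof}
Replacing $\mu$ by $\frac12(\delta_\id+\mu)$ does not change the harmonic functions, so we assume that $\mu\{\id\}>0$. Let $\zeta$ be independent of the walk, with a continuous compactly supported density $\nu$. Let $q_n$ be the density of $\zeta X_n$, and write $q_n^h(x)=q_n(xh^{-1})$. Haar measure is bi-invariant, so $q_{n+1}=\int q_n^h\,\mu(dh)$ and $q_n\le\|\nu\|_\infty$.

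The entropy $S_n=-\int q_n\log q_n$ is at least $-\log\|\nu\|_\infty$. For an upper bound, apply Gibbs' inequality with a density proportional to $(1+|x|)^{-d-1}$, and then Lemma~\ref{lem:bch}. This gives
\[
 S_n\le C+(d+1)\,\E\log(1+|\zeta X_n|)\le C_\nu+C\log(n+1)+C\,\E\max_{i\le n}\log(1+|h_i|)=o(n).
\]
The last equality holds because $\log(1+|h_1|)$ is integrable. On the other hand, Pinsker's inequality gives
\[
 S_{n+1}-S_n=\int\Big(\int q_n^h\log\frac{q_n^h}{q_{n+1}}\Big)\mu(dh)\ge\frac12\int\|q_n^h-q_{n+1}\|_1^2\,\mu(dh).
\]
So there is a subsequence along which $\|q_n^h-q_{n+1}\|_1\to0$ for $\mu$-almost every $h$, and in particular for $h=\id$. Consequently the set
\[
 \Gamma=\{h\in G:\|q_n^h-q_n\|_1\to0\text{ along this subsequence}\}
\]
has full $\mu$-measure. It is a subgroup, since right translations are isometries of $L^1$. It is dense because $\mu$ is adapted. By Lemma~\ref{lem:dense}, $\Gamma\cap G_r$ is dense in $G_r$.

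Let $f$ be bounded, continuous and harmonic, and put $f_\nu(x)=\int f(xy)\nu(y)\,dy$. Harmonicity gives $f_\nu(x)=\int f(xy)q_n(y)\,dy$ for every $n$. An element $z\in\Gamma\cap G_r$ is central, so
\[
 |f_\nu(xz)-f_\nu(x)|\le\|f\|_\infty\|q_n^z-q_n\|_1\longrightarrow0
\]
along the subsequence. By continuity, $f_\nu$ is invariant under $G_r$. Letting $\nu$ concentrate at $\id$ shows that $f$ is too. Thus $f$ descends to a harmonic function for the image of $\mu$ on $G/G_r$. That image is adapted and has a finite logarithmic moment, so induction on $r$ completes the proof.
\end{proof}

To pass to groups which are not simply connected, we need to know that a compact central subgroup cannot carry a harmonic function. The following is a routine martingale argument.

\begin{lemma}\label{lem:compact}
Let $G$ be a connected nilpotent Lie group, $K$ a compact central subgroup, and $\mu$ an adapted probability measure on $G$. If the image of $\mu$ on $G/K$ is Liouville, then so is $\mu$.
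\end{lemma}

\begin{proof}
Let $f$ be a bounded continuous complex-valued harmonic function. Convolution on the left preserves harmonicity. So we may assume that $\sup_x|f(yx)-f(x)|\to0$ as $y\to\id$. Taking Fourier coefficients along $K$, we may also assume that $f(kx)=\chi(k)f(x)$ for all $k\in K$, where $\chi$ is a character of $K$.

For each $x$, the bounded martingale $f(xX_n)$ has an almost sure limit $M(x)$, and $f(x)=\E M(x)$. For $g\in G$, consider the function
\[
 x\longmapsto\E\big[M(gx)\overline{M(x)}\big]=\lim_n\E\big[f(gxX_n)\overline{f(xX_n)}\big].
\]
It is bounded, continuous, harmonic and $K$-invariant. By hypothesis it is a constant, say $\varphi_g$. The Markov property shows that the conditional expectation of $M(gx)\overline{M(x)}$ given $h_1,\dots,h_n$ is $\varphi_g$, for every $n$. Hence $M(gx)\overline{M(x)}=\varphi_g$ almost surely. In particular $|M(x)|^2=\varphi_\id$. Multiplying the previous identity by $M(x)$ and taking expectations gives
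\[
 \varphi_\id\,f(gx)=\varphi_g\,f(x).
\]

Suppose that $f$ is not identically zero. Then $\varphi_\id>0$, and $\psi(g)=\varphi_g/\varphi_\id$ is a bounded continuous multiplicative function, hence a unitary character of $G$. Also $f=f(\id)\psi$. Harmonicity gives $\int\psi\,d\mu=1$, so $\psi=1$ on the support of $\mu$. Since $\mu$ is adapted, $\psi\equiv1$ and $f$ is constant.
\end{proof}

\begin{theorem}\label{thm:class}
A connected nilpotent Lie group $G$ has the Choquet--Deny property if and only if $[G,[G,G]]$ has compact closure. Otherwise some symmetric adapted measure on $G$ fails to be Liouville. In particular, a simply connected nilpotent Lie group has the property if and only if its step is at most two.
\end{theorem}

\begin{proof}
The maximal compact subgroup $K$ of $G$ is a central torus, and $G/K$ is simply connected. So $[G,[G,G]]$ has compact closure exactly when it lies in $K$, that is, when $G/K$ has step at most two.

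Suppose this is so. Every adapted measure on a locally compact nilpotent group of step at most two is Liouville \cite{Johnson}. Lemma~\ref{lem:compact} then shows that $G$ has the Choquet--Deny property.

If $G/K$ has step at least three, take $\mu$ and $f$ on $G/K$ from Theorem~\ref{thm:main}. The unique $K$-invariant lift of $\mu$ to $G$ is symmetric and adapted. The pull-back of $f$ is a non-constant bounded continuous harmonic function for this lift.
\end{proof}

\section{Conclusion}\label{sec:conc}

Beyond step two, nilpotence does not guarantee the Liouville property, even for symmetric walks (Theorem~\ref{thm:main}). The smallest example given by our construction is the four-dimensional Engel group, which underlies the Kolmogorov diffusion with two time integrals. A logarithmic moment restores the property (Theorem~\ref{thm:log}), and the connected nilpotent Lie groups which need no moment hypothesis are identified in Theorem~\ref{thm:class}.

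A small gap remains in the moment condition. Theorem~\ref{thm:log} applies when the tail of $\log(1+|h_1|)$ is integrable, whereas our examples have a tail of order at most $(\log y)^3/y$. We have not tried to optimize the power $3$, and we do not know the exact borderline. Nor have we identified the full Poisson boundary of the walk \eqref{eq:step}.

Finally, every connected Lie group with the Choquet--Deny property has only Liouville adapted walks on its quotients, so Theorem~\ref{thm:main} rules out all connected Lie groups having a simply connected nilpotent quotient of step three. It would be interesting to complete the classification among connected Lie groups of polynomial growth, where rotations act alongside the shear.

\end{document}
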